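# Openness of Bridgeland stability and two problems of Abramovich and Polishchuk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that semistability is open in families for every Bridgeland stability condition on a smooth and proper category over an algebraically closed field. Hence semistable objects always form an algebraic stack, and the generic flatness problem of Abramovich and Polishchuk has a positive answer for hearts of stability conditions. For general noetherian hearts the answer is negative: we construct a counterexample by flopping infinitely many curves on a Calabi–Yau threefold. We also construct a stability condition on a ruled surface whose semistable objects of a fixed numerical class are unbounded. It disproves the mass-Hom conjecture of Halpern-Leistner and Robotis as stated.

## 1. Introduction

### 1.1. The problems

Let $X$ be a smooth projective variety and let $\mathcal A\subset D^b(X)$ be a noetherian heart of a bounded t-structure. For each smooth quasi-projective variety $S$, Abramovich and Polishchuk constructed a heart $\mathcal A_S\subset D^b(X\times S)$. They isolated two remaining problems in the construction of moduli spaces of semistable objects ([AP, §6]; see also [To, §1.3]).

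**Generic flatness** [AP, Problem 3.5.1]. Given $E\in\mathcal A_S$, is there a dense open $U\subset S$ such that the derived fibre $E_s$ lies in $\mathcal A$ for every closed point $s\in U$?

**Boundedness.** For a numerical stability condition with noetherian heart, do the semistable objects of phase $1$ and fixed numerical class form a bounded family?

### 1.2. Previous results

Abramovich and Polishchuk proved generic flatness when $S$ is a curve. In general they obtained a dense, but possibly non-open, set of points [AP, Lemma 3.5.2, Proposition 3.5.3].

Both properties were proved for the standard stability conditions on K3 and abelian surfaces by Toda [To], and on threefolds satisfying a Bogomolov–Gieseker inequality by Piyaratne and Toda [PT]. Openness and boundedness are axioms in the theory of [BLM+]. In characteristic zero they yield proper good moduli spaces [AHH].

Halpern-Leistner and Robotis [HR] obtained algebraic stacks and proper moduli spaces from a *mass-Hom bound*. This requires, for each object $G$, a constant $c_G$ with
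$$\dim\operatorname{Hom}(G,E)\le c_G\,m_\sigma(E)\quad\text{for all }E,$$
where $m_\sigma$ is the mass. They conjectured that every stability condition on a smooth and proper category has such a bound [HR, Conjecture 1].

Li, Liu, Liu, Macrì, Perry, Stellari and Zhao [LLL+], building on [Li], proved the bound and the existence of moduli spaces on a distinguished component of the stability manifold of every projective variety. They note that, for an arbitrary stability condition, it is unknown whether semistable objects form an algebraic stack, and if so whether that stack has a proper good moduli space [LLL+, §1.1].

### 1.3. New results

As in [HR, LLL+], a *stability condition* $\sigma=(Z,\mathcal P)$ is taken with respect to a homomorphism $v:K_0(\mathcal D)\to\Lambda$ to a lattice of finite rank. It is required to satisfy the support property $\|v(E)\|\le C|Z(E)|$ for semistable $E$.

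We write $\phi^\pm$ for the extreme Harder–Narasimhan phases, with $\phi^+(0)=-\infty$ and $\phi^-(0)=+\infty$. Their definition over extension fields is recalled in §3.

**Theorem A.** *Let $B$ be a smooth and proper dg algebra over an algebraically closed field $k$, and let $\sigma$ be any stability condition on $\mathcal D=\operatorname{Perf}(B)$. Let $R$ be a commutative $k$-algebra and $E\in\operatorname{Perf}(B\otimes R)$.*

1. *The functions $x\mapsto\phi^\pm(E_x)$ on $\operatorname{Spec}R$ take finitely many values. The function $\phi^+$ is upper semicontinuous and $\phi^-$ is lower semicontinuous.*
2. *For every $a\in\mathbb R$, the set of $x$ such that $E_x$ lies in the base change of the heart $\mathcal P((a,a+1])$ is open. In particular, this heart satisfies generic flatness.*
3. *For every $\phi$, the objects of $\mathcal P(\phi)$ form an algebraic stack locally of finite type over $k$.*

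This applies to $D^b(X)$ for $X$ smooth and proper, and to its admissible subcategories. No boundedness hypothesis is made.

**Theorem B.** *There exist a smooth projective complex Calabi–Yau threefold $X$ and a bounded t-structure on $D^b(X)$ whose heart is noetherian and fails generic flatness. The failure occurs over a smooth projective surface $S$.*

By the result for curves, the dimension of $S$ is the smallest possible.

**Theorem C.** *There exist a smooth projective complex surface $X$ and a numerical stability condition $\sigma$ on $D^b(X)$, with discrete central charge and noetherian heart, such that:*

1. *$\sigma$ has no mass-Hom bound;*
2. *the semistable objects of phase $1$ and Chern character $(-2,0,0)$ are unbounded, so their stack has no proper good moduli space.*

Thus both problems of [AP] have negative answers as posed, while generic flatness holds whenever the heart comes from a stability condition.

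The lattice $\Lambda$ in Theorem C has rank two, which is permitted in [HR]. The example does not have the support property on the full numerical Grothendieck group, a property that any mass-Hom bound would imply [Ch]. We do not decide boundedness under that additional hypothesis.

### 1.4. Method

Some of our arguments resemble the local-to-global method of Lank [La]. He shows that étale pullback is t-exact for tensor t-structures generated by coherent complexes, and that it is essentially dense on bounded coherent categories [La, Propositions 1.3, 1.4]. Whether truncations exist in $D^b_{\mathrm{coh}}$ can then be decided on a cover. Our t-structures are not tensor t-structures, so we prove the compatibilities we need.

For Theorem B we prescribe a different t-structure near each of infinitely many curves and verify the truncation triangles on open covers. Each coherent complex turns out to need only finitely many of the modifications. The use of an infinite configuration that meets small subvarieties only finitely often is inspired by the critically dense sets of [ASZ, KRS].

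For Theorem A, generated aisles and t-exactness of flat pullback give a one-sided version of the open heart property of [AP]. This controls $\phi^-$. We then control $\phi^+$ by applying the same result to the opposite category. The opposite of a noetherian heart is rarely noetherian, but the opposite of a stability condition is again a stability condition.

Theorem C applies the tilting construction of [Br2, AB] to a strictly nef divisor that is not ample.

## 2. Base change of t-structures

Let $k$, $B$ and $\mathcal D$ be as in Theorem A. For a commutative $k$-algebra $R$, put $D_R=D(B\otimes R)$ and $\mathcal D_R=\operatorname{Perf}(B\otimes R)$. Tensor products are derived, and $E_x=E\otimes_R\kappa(x)$.

Fix a bounded t-structure on $\mathcal D$ with heart $\mathcal A$. Let $D_R^{\le0}$ be the closure of $\{F\otimes R:F\in\mathcal D^{\le0}\}$ under coproducts and extensions. It is the aisle of a t-structure [AJS, Theorem A.1], whose heart we denote by $\mathcal A_R$.

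For $R=k$, the aisle is $\operatorname{Ind}(\mathcal D^{\le0})$ and the heart is $\operatorname{Ind}(\mathcal A)$. The inclusion $\mathcal D\subset D_k$ is t-exact, and cohomology commutes with filtered colimits [AGH, Proposition 2.13].

**Lemma 2.1.** *The forgetful functor $u:D_R\to D_k$ is t-exact and conservative. Base change along $R\to R'$ is right t-exact, and it is t-exact if $R'$ is flat over $R$.*

*Proof.* The functor $u$ is clearly conservative, and it is left t-exact by adjunction. It preserves coproducts and sends $F\otimes R$ to a sum of copies of $F$, so it is right t-exact.

Base change preserves the generators of the aisle. If $R'$ is flat, Lazard's theorem writes $u(Y\otimes_RR')$ as a filtered colimit of finite sums of copies of $u(Y)$. This gives left t-exactness. ∎

In particular, membership in $D^{\le0}$ or $D^{\ge0}$ is unchanged by extension of fields.

For the rest of this section, **$\mathcal A$ is noetherian and $R$ is finitely generated over $k$**. Call $Y\in D_R$ *coherent* if it is bounded and each $H^i(Y)$ is a noetherian object of $\mathcal A_R$. Coherent objects form a thick subcategory.

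**Lemma 2.2.**

1. *Every object of $\mathcal D_R$ is coherent.*
2. *If $Y\in D_R^{\le b}$ is coherent, there is a map $F\otimes R\to Y$ with $F\in\mathcal D^{\le b}$ that is surjective on $H^b$.*
3. *If $Y$ is coherent and $G\in\mathcal D$, then $\operatorname{Hom}(G\otimes R,Y)$ is a finite $R$-module.*

*Proof.* (1) For $F\in\mathcal A$, the categorical Hilbert basis theorem [AZ, §B5] says that $F\otimes R$ is noetherian among $R$-module objects of $\operatorname{Ind}(\mathcal A)$. The functor induced by $u$ from $\mathcal A_R$ to that category is exact and conservative. So $F\otimes R$ is noetherian in $\mathcal A_R$. These objects generate $\mathcal D_R$ as a thick subcategory.

(2) Write $u(Y)$ as a filtered colimit of objects $F_\alpha\in\mathcal D^{\le b}$. The images of $H^b(F_\alpha\otimes R)\to H^b(Y)$ form a directed family, so there is a largest one, say $M$. The object $u(M)$ contains the image of each $H^b(F_\alpha)$. Hence $M=H^b(Y)$.

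(3) The category $\mathcal D$ has a Serre functor and its t-structure is bounded, so $\operatorname{Hom}(G,\mathcal D^{\le-N})=0$ for some $N$. By compactness and adjunction, $\operatorname{Hom}(G\otimes R,D_R^{\le-N})=0$.

Now use induction on $b$, where $Y\in D_R^{\le b}$. The cone $Y'$ of the map in (2) is coherent and lies in $D_R^{\le b-1}$. The claim follows from the exact sequence
$$\operatorname{Hom}(G,F)\otimes R\to\operatorname{Hom}(G\otimes R,Y)\to\operatorname{Hom}(G\otimes R,Y').\qquad∎$$

For $M\in\mathcal A_R$ and $I=(t_1,\dots,t_n)$, let $IM$ be the image of $(t_i):M^{\oplus n}\to M$. Write $M_f=M\otimes_RR_f$.

**Lemma 2.3.** *If $M$ is noetherian and $IM=M$, then $M_f=0$ for some $f\in1+I$.*

*Proof.* By Lemma 2.2(2), $M$ is a quotient of $F\otimes R$ for some $F\in\mathcal A$. Hence each $M_f$ is noetherian over $R_f$. Also $\operatorname{End}(M)\subset\operatorname{Hom}(F\otimes R,M)$ is a finite $R$-module.

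Suppose $I=(t)$. A surjective endomorphism of a noetherian object is invertible, so $t^{-1}\in\operatorname{End}(M)$. This element is integral over $R$. Multiplying an integral equation of degree $d$ by $t^d$ shows that an element of $1+(t)$ kills $M$.

For $n>1$, induction gives $f\in1+(t_1,\dots,t_{n-1})$ with $(M/t_nM)_f=0$. The principal case over $R_f$ then gives $M_{fg}=0$ for some $g=f^e+t_nr$ with $r\in R$. Finally, $fg\in1+I$. ∎

The following is a one-sided form of [AP, Propositions 3.3.2 and 3.5.3].

**Proposition 2.4.** *Let $E\in\mathcal D_R$.*

1. *If $E_s\in\mathcal D^{\le0}$ at a closed point $s$, then $E_x\in D^{\le0}_{\kappa(x)}$ for all $x$ in a neighbourhood of $s$.*

*Suppose moreover that $R$ is a domain with fraction field $K$.*

2. *If $E_K\in D_K^{\le0}$, then $E_s\in\mathcal D^{\le0}$ for all closed points $s$ in a dense open set.*
3. *If $E_K\in D_K^{\ge0}$, then $E_s\in\mathcal D^{\ge0}$ for a dense set of closed points $s$.*

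*Proof.* (1) Let $\mathfrak m=(t_1,\dots,t_n)$ be the ideal of $s$. Suppose $E\in D_R^{\le b}$ with $b\ge1$, and put $M=H^b(E)$. For every $R$-module $Q$ we have $E\otimes_RQ\in D_R^{\le b}$. Therefore $E^{\oplus n}\to E\otimes_R\mathfrak m$ is surjective on $H^b$.

The triangle $E\otimes_R\mathfrak m\to E\to E_s$ now gives $u(M/\mathfrak mM)=H^b(E_s)=0$. By Lemma 2.3, $M$ vanishes after localizing around $s$. After finitely many such steps $E\in D_R^{\le0}$, and Lemma 2.1 applies.

(2) Let $M$ be noetherian. The kernels $M[f]$ of the nonzero elements $f\in R$ form a directed family. Choose $f$ with $M[f]$ largest. Every nonzero element of $R$ then acts injectively on $M/M[f]$, and hence on $M_f$. Passing to a filtered colimit shows that $M_f\to M_K$ is injective.

After localizing $R$, we may therefore assume that every nonzero element of $R$ acts injectively on every $H^i(E)$, and that $H^i(E)=0$ whenever $H^i(E_K)=0$. This proves (2).

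(3) It suffices to find one such point, since the result can then be applied to every nonempty affine open subset. We use induction on $\dim R$; the case $R=k$ is trivial.

Localize as in (2), so that $E\in D_R^{\ge0}$. Localizing further, we may assume that $R$ is regular and has a nonzero principal prime ideal $(t)$. Since $t$ is injective on $H^0(E)$, the cone $E\otimes_RR/(t)$ of $t$ lies in $D^{\ge0}$. So does its generic fibre over $R/(t)$. Apply the induction hypothesis to $R/(t)$. ∎

## 3. Proof of Theorem A

For a field extension $K/k$, let $\mathcal P_K(>a)\subset D_K$ be the aisle obtained from $\mathcal P(>a)$ as in §2. Let $\mathcal P_K(\le a)$ be its right orthogonal. This is the usual base change of t-structures [Po, BLM+]. For $E\in\mathcal D_K$, set
$$\phi^-(E)=\sup\{a:E\in\mathcal P_K(>a)\},\qquad \phi^+(E)=\inf\{a:E\in\mathcal P_K(\le a)\}.$$
These numbers are invariant under field extension, and for $K=k$ they are the usual phases. An object is semistable of phase $\phi$ when both equal $\phi$.

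**Lemma 3.1.** *For $a<b$, there is a bounded t-structure on $\mathcal D$ with noetherian heart whose aisle $\mathcal U$ satisfies*
$$\mathcal P(>b)\subset\mathcal U\subset\mathcal P(>a).$$

*Proof.* Put $\epsilon=(b-a)/3$. By the deformation theorem [Br1, Ba], the map $\sigma\mapsto Z$ is a local homeomorphism to $\operatorname{Hom}(\Lambda,\mathbb C)$. So there is a stability condition $\sigma'=(Z',\mathcal P')$ with $Z'(\Lambda)\subset\mathbb Q[i]$ and $|\phi^\pm_{\sigma'}-\phi^\pm_\sigma|<\epsilon$ on all nonzero objects.

Choose $c\in(a+\epsilon,b-\epsilon)$ such that the ray $\mathbb R_{>0}e^{i\pi c}$ meets $\mathbb Q[i]$. For such $Z'$ and $c$, the heart $\mathcal P'((c,c+1])$ is noetherian ([AP, Proposition 5.0.1]; see [To, Remark 2.7]). Take $\mathcal U=\mathcal P'(>c)$. ∎

**Proposition 3.2.** *Let $R$ be finitely generated and $E\in\mathcal D_R$. Then Theorem A(1) holds on the set of closed points of $\operatorname{Spec}R$.*

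*Proof.* *Finitely many values.* Mass is additive on direct sums, invariant under shifts, and subadditive in exact triangles [Ik, Proposition 3.3]. Consider the objects $E\in\mathcal D_R$ for which $m_\sigma(E_s)$, $\phi^+(E_s)$ and $-\phi^-(E_s)$ are bounded above independently of $s$. They form a thick subcategory containing $B\otimes R$, which is therefore all of $\mathcal D_R$.

By the support property, the Harder–Narasimhan factors of the objects $E_s$ have only finitely many classes in $\Lambda$. Their phases are bounded, so only finitely many phases occur.

*Semicontinuity of $\phi^-$.* Suppose $\phi^-(E_s)>a$. Choose $b$ with $a<b<\phi^-(E_s)$, and take $\mathcal U$ as in Lemma 3.1. Then $E_s\in\mathcal U$. By Proposition 2.4(1), $E_{s'}\in\mathcal U\subset\mathcal P(>a)$ for all closed points $s'$ near $s$.

*Semicontinuity of $\phi^+$.* The algebra $B^{\mathrm{op}}$ is smooth and proper. The functor
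$$E\mapsto E^\vee=\operatorname{RHom}_{B\otimes R}(E,B\otimes R)$$
is an anti-equivalence from $\operatorname{Perf}(B\otimes R)$ to $\operatorname{Perf}(B^{\mathrm{op}}\otimes R)$, and it commutes with base change. Define
$$\mathcal P^\vee(\phi)=\mathcal P(-\phi)^\vee,\qquad v^\vee(F^\vee)=v(F),\qquad Z^\vee=\overline Z.$$
These data form a stability condition $\sigma^\vee$ on $\operatorname{Perf}(B^{\mathrm{op}})$: duality reverses Harder–Narasimhan filtrations and preserves the support inequality. We have
$$\phi^+_\sigma(E_s)=-\phi^-_{\sigma^\vee}\big((E^\vee)_s\big).$$
Apply the semicontinuity of $\phi^-$ to $\sigma^\vee$ and $E^\vee$. ∎

Now let $R$ be a finitely generated domain with fraction field $K$. By Proposition 3.2, $\phi^-(E_s)$ and $\phi^+(E_s)$ have constant values $\alpha$ and $\beta$ on the closed points of a dense open set.

**Lemma 3.3.** *For every $a\in\mathbb R$,*
$$E_K\in\mathcal P_K(>a)\iff\alpha>a,\qquad E_K\in\mathcal P_K(\le a)\iff\beta\le a.$$

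*Proof.* If $\alpha>a$, choose $b\in(a,\alpha)$. Lemma 3.1 and Proposition 2.4(1) give $E_K\in\mathcal P_K(>a)$.

Conversely, suppose $E_K\in\mathcal P_K(>a)$. A compact object in the closure of a set of compact objects under coproducts and extensions is a summand of a finite extension of them [Ne, Proposition 1.9]. Only finitely many objects of $\mathcal P(>a)$ are involved, so $E_K\in\mathcal P_K(>b)$ for some $b>a$. Lemma 3.1 and Proposition 2.4(2) give $\alpha>a$.

Suppose $\beta\le a$, and let $F\in\mathcal P(>a)$. The complex $\operatorname{RHom}(F\otimes R,E)$ is perfect over $R$ and commutes with base change. Its fibre at a general closed point has $H^0=0$. By semicontinuity, $\operatorname{Hom}(F\otimes K,E_K)=0$. Hence $E_K\in\mathcal P_K(\le a)$.

Conversely, suppose $E_K\in\mathcal P_K(\le a)$. For $b>a$, take $\mathcal U$ as in Lemma 3.1. Then $E_K$ is right orthogonal to the base change of $\mathcal U$. Proposition 2.4(3) gives $E_s\in\mathcal U^\perp\subset\mathcal P(\le b)$ for a dense set of $s$. Thus $\beta\le b$ for every $b>a$. ∎

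*Proof of Theorem A.* A perfect module descends to a finitely generated subalgebra of $R$, and the conditions on fibres are invariant under field extension. So we may assume that $R$ is finitely generated.

By Lemma 3.3, $\phi^\pm(E_x)$ is the value of $\phi^\pm$ at a general closed point of $\overline{\{x\}}$. A point $x$ lies in a given open set exactly when a general closed point of $\overline{\{x\}}$ does. Hence (1) follows from Proposition 3.2.

Because the functions take finitely many values, all four conditions
$$\phi^->a,\qquad \phi^-\ge a,\qquad \phi^+<b,\qquad \phi^+\le b$$
are open. By Lemma 3.3, the locus in (2) is $\{\phi^->a,\ \phi^+\le a+1\}$, so it is open.

Over an affine base, the constant family of hearts of [AP, Po] is the restriction of the heart in §2 [Po, Theorem 3.3.6]. By Lemma 2.1, an object of this heart over an integral base has its generic fibre in the heart. The open locus is therefore dense, which is generic flatness.

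For (3), the higher stack $R\mapsto\operatorname{Perf}(B\otimes R)^{\simeq}$ is locally geometric and locally of finite presentation [TV, Theorem 3.6]. The conditions $\phi^-\ge\phi$ and $\phi^+\le\phi$ define an open substack. Its objects lie fibrewise in a heart, so they have no negative self-extensions. The substack is therefore $1$-truncated, and hence an algebraic stack locally of finite type. For $D^b(X)$, it is an open substack of Lieblich's stack [Lie]. ∎

Numerical classes are locally constant in families. If $v$ is numerical, fixing the class in $\Lambda$ therefore selects an open and closed substack.

## 4. Flopping infinitely many curves

From now on we work over $\mathbb C$.

Let $X$ be a smooth projective threefold. By a *flopping curve* we mean a smooth rational curve $C\subset X$ with normal bundle $\mathcal O(-1)^{\oplus2}$ that is the exceptional locus of a birational morphism to a normal projective variety.

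Its Atiyah flop $X^+$ is smooth and projective [KM, §6.2]. The blow-up $p:W\to X$ of $C$ is also the blow-up $q:W\to X^+$ of a curve $C^+$. The exceptional divisor is $E\cong\mathbb P^1\times\mathbb P^1$, with normal bundle $\mathcal O(-1,-1)$, and $p,q$ restrict to its two projections. The functor $Rq_*Lp^*$ is an equivalence [BO, Theorem 3.6].

**Theorem 4.1.** *Let $C_1,C_2,\dots$ be pairwise disjoint flopping curves on $X$ such that*

$(*)$ *every closed subset of $X$ of dimension at most one meets only finitely many $C_j$.*

*Put $N=\bigcup_jC_j$. There is a bounded t-structure on $D^b(X)$ with noetherian heart $\mathcal B$ such that, for closed points $x$,*
$$\mathcal O_x\in\mathcal B\iff x\notin N.$$

By $(*)$, an integral surface in $X$ contains only finitely many $C_j$, since each such curve meets a hyperplane section of the surface.

### 4.1. The local models

Fix a very ample line bundle $H$ and put $a_j=j\,(H\cdot C_j)$. Using the flop $X_j^+$ of $C_j$, define
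$$\Psi_j(F)=Rq_*\big(Lp^*F\otimes\mathcal O(-a_jE_j)\big)\in D^b(X_j^+).$$

Let $L$ be a line bundle on $X$ and put $e=L\cdot C_j$. Then $p^*L(eE_j)$ has degree zero on the fibres of $q$, so it equals $q^*L^+$ for a line bundle $L^+$. In particular,
$$\Psi_j(F)=(H^+)^{-j}\otimes Rq_*Lp^*(F\otimes H^j).$$
Thus $\Psi_j$ is an equivalence. Its inverse is its right adjoint,
$$\Psi_j^{-1}(T)=Rp_*\big(Lq^*T\otimes\mathcal O((a_j+1)E_j)\big).\tag{4.1}$$

Call a coherent sheaf $G$ on $X$ *good at $j$* if $\Psi_j(G)$ is a sheaf and has no nonzero subsheaf supported on $C_j^+$. This condition depends only on $G$ near $C_j$, and it is preserved by extensions.

**Lemma 4.2.** *Every coherent sheaf is good at all but finitely many $j$.*

*Proof.* Every coherent sheaf has a finite filtration with quotients $L|_V$, where $L$ is a line bundle on $X$ and $V$ is an integral closed subscheme [Ha2, I.7.4]. It suffices to treat these quotients.

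If $\dim V\le1$, then $V$ misses almost all $C_j$ by $(*)$.

Suppose $V=X$. For large $j$, the bundle $L\otimes H^j$ is ample, so $r=L\cdot C_j+a_j>0$. Then
$$\Psi_j(L)=L^+\otimes Rq_*\mathcal O(-rE_j)=L^+\otimes I_{C_j^+}^{\,r}$$
is a torsion-free sheaf of rank one.

Suppose $V$ is a surface. For large $j$, the map $\Psi_j(L(-V))\to\Psi_j(L)$ is a nonzero map between torsion-free sheaves of rank one. It is injective, so its cone $\Psi_j(L|_V)$ is a sheaf.

For large $j$ we also have $C_j\not\subset V$, so $V\cap C_j$ is finite. Since $V$ is a Cohen–Macaulay surface, the complex of local cohomology sheaves $R\Gamma_{C_j}(L|_V)$ lies in degrees $\ge2$.

Let $T$ be a coherent sheaf supported on $C_j^+$. The fibres of $p$ have dimension at most one. By (4.1), $\Psi_j^{-1}T$ is therefore supported on $C_j$ and lies in degrees $\le1$. Hence
$$\operatorname{Hom}(T,\Psi_j(L|_V))=\operatorname{Hom}\big(\Psi_j^{-1}T,R\Gamma_{C_j}(L|_V)\big)=0.\qquad∎$$

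### 4.2. Finitely many flops

Write $N_n=C_1\cup\dots\cup C_n$. For $j\le n$, put
$$U_{n,j}=X\setminus\bigcup_{i\le n,\ i\ne j}C_i.$$
Glue the corresponding open subsets of the varieties $X_j^+$ along $X\setminus N_n$. The result is a smooth scheme $X_n$ of finite type, which need not be projective.

The blow-up $p_n:W_n\to X$ of $N_n$ is also the blow-up $q_n:W_n\to X_n$ of $C_1^+\cup\dots\cup C_n^+$. Define
$$\Phi_n(F)=Rq_{n*}\Big(Lp_n^*F\otimes\mathcal O\big(-\textstyle\sum_{j\le n}a_jE_j\big)\Big).$$

Suppose an open set $U\subset X$ contains or is disjoint from each of $C_1,\dots,C_n$. It then corresponds to the open set $q_n(p_n^{-1}U)\subset X_n$. By flat base change, $\Phi_n$ commutes with restriction to corresponding open sets. This gives three compatibilities:

- **(L1)** Over $X\setminus N_n$, the functor $\Phi_n$ is the identity.
- **(L2)** Over $U_{n,j}$, the functor $\Phi_n$ agrees with $\Psi_j$.
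- **(L3)** For $m\ge n$, the functors $\Phi_m$ and $\Phi_n$ agree over $X\setminus(C_{n+1}\cup\dots\cup C_m)$.

**Lemma 4.3.** *The functor $\Phi_n:D^b(X)\to D^b(X_n)$ is an equivalence. Its inverse also commutes with restriction to corresponding open sets.*

*Proof.* Grothendieck duality gives a right adjoint, defined by the analogue of (4.1). This adjoint, together with the unit and counit, commutes with restriction to corresponding open sets. We may therefore check that the unit and counit are isomorphisms over each $U_{n,j}$.

Every bounded coherent complex on an open subset of $X$ or $X_j^+$ is a summand of the restriction of such a complex. This is the classical open immersion case of [La, Proposition 1.4]. The claim now follows from (L2), because $\Psi_j$ is an equivalence. ∎

### 4.3. The limiting t-structure

Below, $D^{\le r}$ and $D^{\ge r}$ refer to standard t-structures. Define
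$$\mathcal L^{\le r}=\{F:\Phi_mF\in D^{\le r}\text{ for all }m\gg0\},$$
$$\mathcal L^{\ge r}=\{F:\Phi_mF\in D^{\ge r}\text{ for all }m\gg0\}.$$

Say that $n$ is *adapted* to $F\in D^b(X)$ if every cohomology sheaf of $F$ is good at every $j>n$. By Lemma 4.2, all large $n$ are adapted to $F$. Adaptedness depends only on $F|_{X\setminus N_n}$.

**Lemma 4.4.** *Suppose $n$ is adapted to $F$ and $\Phi_nF\in D^{\le r}$. Then $\Phi_mF\in D^{\le r}$ for all $m\ge n$. The same holds for $D^{\ge r}$.*

*Proof.* The scheme $X_m$ is covered by the open set in (L3) and the open sets corresponding to $U_{m,j}$ for $n<j\le m$. On the first, the assertion is the hypothesis.

On $U_{m,j}\subset X\setminus N_n$, the complex $F$ satisfies the given bound by (L1). The functor $\Psi_j$ sends each cohomology sheaf of $F$ to a sheaf. By (L2), $\Phi_mF$ satisfies the same bound over $U_{m,j}$. ∎

**Proposition 4.5.** *The pair $(\mathcal L^{\le0},\mathcal L^{\ge0})$ is a bounded t-structure on $D^b(X)$.*

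*Proof.* The shift axiom is clear. Orthogonality follows by applying the equivalence $\Phi_m$ with $m$ large.

Given $F$, choose $n$ adapted to $F$. Transporting the standard truncation triangle of $\Phi_nF$ gives a triangle
$$F'\to F\to F''\to F'[1]$$
with $\Phi_nF'\in D^{\le0}$ and $\Phi_nF''\in D^{\ge1}$. By (L1), its restriction to $X\setminus N_n$ is the standard truncation triangle of $F$. Hence $n$ is adapted to both $F'$ and $F''$.

Lemma 4.4 gives $F'\in\mathcal L^{\le0}$ and $F''\in\mathcal L^{\ge1}$. The same lemma gives boundedness, because $\Phi_nF$ is bounded. ∎

Let $\mathcal B$ be the heart of this t-structure.

**Proposition 4.6.** *The category $\mathcal B$ is noetherian.*

*Proof.* Let $K_1\subset K_2\subset\dots\subset F$ be a chain in $\mathcal B$.

*Step 1: reduction to objects supported on the curves.* The images of the maps $\mathcal H^0(K_r)\to\mathcal H^0(F)$ of ordinary cohomology sheaves stabilize, say for $r\ge r_0$. By (L1), the stalk functor at any scheme point $x\notin N$ is t-exact for the new t-structure. Hence, for $r\ge r_0$, the object $K_r/K_{r_0}$ has zero stalk at every such point.

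Its support is closed, and each of the finitely many generic points of that support lies on some $C_j$. After replacing $F$ by $F/K_{r_0}$, we may thus assume that each $K_r$ is supported on finitely many of the curves.

*Step 2: a uniform finite set of curves.* Choose $n$ adapted to $F$ such that $\Phi_nF$ is a sheaf. By (L1), $F$ equals $\mathcal H^0(F)$ outside $N_n$.

Fix $r$. Choose $m\ge n$ so large that $K_r$ is supported on $N_m$ and both $\Phi_mK_r$ and $\Phi_m(F/K_r)$ are sheaves. Then $\Phi_mK_r$ is a subsheaf of $\Phi_mF$ supported on $C_1^+\cup\dots\cup C_m^+$.

For $n<j\le m$, the sheaf $\mathcal H^0(F)$ is good at $j$. By (L2), $\Phi_mK_r$ must vanish near $C_j^+$. Lemma 4.3 now shows that $K_r$ is supported on $N_n$. By (L3), $\Phi_nK_r$ is a subsheaf of $\Phi_nF$.

The integer $n$ does not depend on $r$. The $\Phi_nK_r$ therefore form an increasing chain of subsheaves of one coherent sheaf on $X_n$. This chain stabilizes, and so does the original one. ∎

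*Proof of Theorem 4.1.* It remains to examine skyscraper sheaves. If $x\notin N$, every $\Phi_m\mathcal O_x$ is a skyscraper sheaf, so $\mathcal O_x\in\mathcal B$.

Suppose $x\in C_j$. The blow-up $p$ is not flat along $p^{-1}(x)\cong\mathbb P^1$. By the local criterion for flatness, $\mathcal H^{-1}(Lp^*\mathcal O_x)\ne0$. The map $q$ is finite on $p^{-1}(x)$, so $Rq_*$ is exact and faithful on coherent sheaves supported there. Thus $\mathcal H^{-1}(\Psi_j\mathcal O_x)\ne0$. By (L2), $\Phi_m\mathcal O_x$ is not a sheaf for any $m\ge j$. ∎

## 5. Proof of Theorem B

We find the required curves on one of Schoen's threefolds [Sc].

**Lemma 5.1.** *There is a rational elliptic surface $f:Y\to\mathbb P^1$ with a countable set $\Sigma$ of sections such that every finite set of closed points of $Y$ is disjoint from some member of $\Sigma$.*

*Proof.* Choose $p_1,\dots,p_8\in\mathbb P^2$ whose sixteen affine coordinates are algebraically independent over $\mathbb Q$. The pencil of cubics through them has nine distinct base points. Every member is integral, since no three of the eight points lie on a line and no six lie on a conic.

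Blow up the base points to obtain $Y$, and let $e_i$ be the exceptional section over $p_i$. The smooth locus of $f$ is a commutative group scheme with identity $e_1$. Let $\Sigma$ consist of the sections
$$s_m=\sum_{i=2}^8m_ie_i,\qquad m\in\mathbb Z^7,$$
where the sum is taken in this group scheme.

We claim that, for each $t\in\mathbb P^1(\mathbb C)$, the homomorphism $m\mapsto s_m(t)$ has infinite image. Otherwise $p_2,\dots,p_8$ are torsion points on the smooth locus of the cubic $Y_t$, with origin $p_1$. They are then algebraic over a field of definition of this cubic and $p_1$. That field can be chosen of transcendence degree at most $9+2<16$, a contradiction.

For $y\in Y$, the set $\{m:y\in s_m\}$ is therefore empty or a coset of a subgroup of infinite index. In either case it lies in an affine hyperplane. Finitely many affine hyperplanes cannot cover $\mathbb Z^7$. ∎

Take two copies $Y_1,Y_2$ of $Y$. Compose the second fibration with an automorphism of $\mathbb P^1$ so that the two sets of critical values are disjoint. Then
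$$X=Y_1\times_{\mathbb P^1}Y_2$$
is a smooth projective Calabi–Yau threefold [Sc]. Denote its projections by $\pi_1,\pi_2$.

For $s_1,s_2\in\Sigma$, put $C(s_1,s_2)=s_1\times_{\mathbb P^1}s_2\cong\mathbb P^1$. Sections of $Y$ are $(-1)$-curves, so this curve has normal bundle $\mathcal O(-1)^{\oplus2}$.

Let $Y_i\to Y_i'$ contract $s_i$. The only positive-dimensional fibre of $X\to Y_1'\times Y_2'$ is $C(s_1,s_2)$. The Stein factorization shows that $C(s_1,s_2)$ is a flopping curve.

**Lemma 5.2.** *There is a sequence of pairwise disjoint curves of the form $C(s_1,s_2)$ satisfying $(*)$.*

*Proof.* We first show that any closed set $V\subset X$ of dimension at most one is disjoint from some $C(s_1,s_2)$. Pick a closed point on each component of $V$, and choose $s_1$ avoiding their images under $\pi_1$. Then $V\cap\pi_1^{-1}(s_1)$ is finite. Choose $s_2$ avoiding its image under $\pi_2$.

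The variety $X$ and all the curves $C(s_1,s_2)$ are defined over a countable algebraically closed field $k_0\subset\mathbb C$. Let $X_0$ be the model of $X$ over $k_0$. Enumerate its closed subsets of dimension at most one as $V_1,V_2,\dots$. Inductively choose $C_j$ disjoint from
$$V_1\cup\dots\cup V_j\cup C_1\cup\dots\cup C_{j-1}.$$

Now let $V\subset X$ be any closed subset of dimension at most one. Spread it out to a closed subscheme $\mathcal V\subset X_0\times T$, where $T$ is an integral $k_0$-variety and all fibres have dimension at most one. Fix $t\in T(k_0)$. The support of $\mathcal V_t$ is some $V_l$.

If $V$ meets $C_j$, the image of $\mathcal V\cap(C_j\times T)$ in $T$ is closed and contains the generic point. It therefore contains $t$. Thus $C_j$ meets $V_l$, which forces $j<l$. ∎

*Proof of Theorem B.* Apply Theorem 4.1 to this sequence. Let $S\subset X$ be a smooth hyperplane section.

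The surface $S$ meets every $C_j$. By $(*)$, the set $S\cap N$ is therefore Zariski dense in $S$. On the other hand, $S$ contains only finitely many $C_j$. Any other integral curve in $S$ meets $N$ in a finite set, again by $(*)$. So there is a closed point $s_0\in S\setminus N$.

Let $G\in D^b(X\times S)$ be the structure sheaf of the graph of $S\hookrightarrow X$. Its derived fibres are $G_s=\mathcal O_s$, and $G_{s_0}\in\mathcal B$. The open heart property [AP, Proposition 3.3.2] says that a complex with one fibre in a noetherian heart lies in the relative heart over a neighbourhood of that point. Hence $G|_{S_0}\in\mathcal B_{S_0}$ for an open neighbourhood $S_0$ of $s_0$.

Let $F\in\mathcal B_S$ be the zeroth cohomology of $G$ for the relative t-structure. Restriction to open sets is t-exact, so $F|_{S_0}\cong G|_{S_0}$. Every nonempty open subset of $S$ contains a closed point $s\in S_0\cap N$, and at such a point $F_s=\mathcal O_s\notin\mathcal B$. ∎

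By Theorem A, $\mathcal B$ is not the heart of any stability condition.

## 6. Proof of Theorem C

We use Mumford's surface [Ha1, Example I.10.6]. There are a curve $\Gamma$ of genus $g\ge2$ and a rank two bundle $V$ of degree zero such that the tautological class $H$ on $X=\mathbb P(V)$ satisfies
$$H^2=0,\qquad H\cdot C>0\quad\text{for every curve }C\subset X.$$
Put $\deg E=H\cdot c_1(E)$ and
$$Z(E)=\operatorname{rk}E-\operatorname{ch}_2(E)+i\deg E.$$
The image $\Lambda$ of $Z$ is a rank two lattice contained in $\tfrac12\mathbb Z+i\mathbb Z$.

### 6.1. The heart

Let $\mathcal T\subset\operatorname{Coh}X$ consist of the sheaves all of whose nonzero torsion-free quotients have positive degree. Torsion sheaves have nonnegative degree, so $\mathcal T$ is closed under extensions as well as quotients. Since $\operatorname{Coh}X$ is noetherian, $\mathcal T$ is part of a torsion pair $(\mathcal T,\mathcal F)$.

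The class $\mathcal F$ consists of the torsion-free sheaves all of whose subsheaves have degree at most zero. Indeed, in a torsion-free sheaf, a subsheaf of minimal rank among those of positive degree belongs to $\mathcal T$.

Let $\mathcal A=\langle\mathcal F[1],\mathcal T\rangle$ be the tilted heart. Then $\operatorname{Im}Z\ge0$ on $\mathcal A$.

**Lemma 6.1.** *If $0\ne E\in\mathcal A$ and $\deg E=0$, then $\mathcal H^0(E)$ has finite length and $Z(E)\le-1$.*

*Proof.* Both $\mathcal H^0(E)$ and $F=\mathcal H^{-1}(E)$ have degree zero. The first is therefore torsion. Since $H$ is positive on every curve, it has finite length.

Suppose $F\ne0$, and put $r=\operatorname{rk}F$. Let $K^+$ be the cone of real divisor classes with positive square and positive intersection with an ample class. By the Hodge index theorem, $H$ is strictly positive on $K^+$. Since $H\cdot c_1(F)=0$, it follows that $c_1(F)^2\le0$.

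Bogomolov's theorem [HL, Theorem 7.3.3] says that if $c_1(F)^2-2r\operatorname{ch}_2(F)<0$, then some nonzero subsheaf $F'\subset F$ satisfies
$$\frac{c_1(F')}{\operatorname{rk}F'}-\frac{c_1(F)}r\in K^+.$$
Such a subsheaf would have positive degree, contrary to $F\in\mathcal F$. Hence $2r\operatorname{ch}_2(F)\le c_1(F)^2\le0$.

Whether or not $F$ vanishes, we obtain
$$Z(E)=-\operatorname{length}\mathcal H^0(E)-\operatorname{rk}F+\operatorname{ch}_2(F)\le-1.\qquad∎$$

**Lemma 6.2.** *The category $\mathcal A$ is noetherian.*

*Proof.* We follow the usual argument for surfaces. Let $E_0\twoheadrightarrow E_1\twoheadrightarrow\cdots$ be epimorphisms in $\mathcal A$. After dropping finitely many terms, the degrees are constant and the maps $\mathcal H^0(E_0)\to\mathcal H^0(E_n)$ are isomorphisms. The kernels $K_n=\ker(E_0\to E_n)$ then have degree zero.

The subsheaves $\mathcal H^{-1}(K_n)\subset\mathcal H^{-1}(E_0)$ stabilize, say for $n\ge n_0$. For such $n$, the torsion-free sheaf $\mathcal H^{-1}(K_n/K_{n_0})$ embeds in the finite length sheaf $\mathcal H^0(K_{n_0})$, so it vanishes. Replacing $E_0$ by $E_{n_0}$, we may assume that every $K_n$ is a sheaf of finite length.

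There are now exact sequences
$$0\to\mathcal H^{-1}(E_0)\to\mathcal H^{-1}(E_n)\to K_n\to0.$$
The first two terms are torsion-free and have the same double dual. So the length of $K_n$ is at most that of $\mathcal H^{-1}(E_0)^{\vee\vee}/\mathcal H^{-1}(E_0)$. By Lemma 6.1, each strict inclusion $K_n\subsetneq K_{n+1}$ increases the length. Hence the chain stabilizes. ∎

By Lemma 6.1, $Z$ is a stability function on $\mathcal A$. A stability function with discrete imaginary part on a noetherian category has Harder–Narasimhan filtrations [MS, Proposition 4.10].

Take $v=Z:K_0(X)\twoheadrightarrow\Lambda$. The support property holds with the norm induced from $\mathbb C$. We obtain a numerical stability condition $\sigma=(Z,\mathcal A)$ with noetherian heart. It is locally finite because $\Lambda$ is discrete, so it also satisfies the hypotheses of [AP].

### 6.2. Unboundedness

For every $n\in\mathbb Z$, the line bundle $\mathcal O(nH)$ has degree zero and lies in $\mathcal F$. Thus $L_n=\mathcal O(nH)[1]$ lies in $\mathcal A$, and $Z(L_n)=-1$. By Lemma 6.1, $L_n$ is a simple object of $\mathcal A$. It is therefore stable of phase $1$ and mass $1$.

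For $n\ge0$, Riemann–Roch on $\Gamma$ gives
$$\dim\operatorname{Hom}(\mathcal O_X,L_n)=h^1(\Gamma,\operatorname{Sym}^nV)\ge(n+1)(g-1).$$
This proves Theorem C(1).

The objects $M_n=L_n\oplus L_{-n}$ are semistable of phase $1$. Since $H^2=0$, they all have Chern character $(-2,0,0)$. The dimensions of $\operatorname{Hom}(\mathcal O_X,M_n)$ are unbounded. By semicontinuity, the $M_n$ cannot all be fibres of one family over a scheme of finite type.

The stack of semistable objects of this phase and Chern character is algebraic by Theorem A, and we have shown that it is not quasi-compact. A good moduli space morphism is quasi-compact, so this stack has no proper good moduli space. The same argument applies to the stack of phase $1$ objects of class $-2\in\Lambda$. This proves Theorem C(2). ∎
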